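# Finite-time degeneration of Teichmüller harmonic map flow between closed manifolds, without stretching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Teichmüller harmonic map flow from a closed surface of any genus at least two into a closed manifold can pinch a geodesic in finite time. Every closed manifold of dimension at least four carries a metric for which this happens. In our examples the image of the collar has bounded length, and no neck forms. This answers negatively the question of Robertson and Rupflin of whether degeneration requires the image to stretch out.

## 1. Introduction

Let $M$ be a closed oriented surface of genus at least two, let $N$ be a closed Riemannian manifold, and let $\eta>0$. The Teichmüller harmonic map flow of Rupflin and Topping [RT1] evolves a map $u:M\to N$ and a hyperbolic metric $g$ by
$$u_t=\tau_g(u),\qquad g_t=\tfrac{\eta^2}{4}\operatorname{Re}\Pi_g\Phi(u,g).\tag{1.1}$$
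Here $\Phi$ is the Hopf differential and $\Pi_g$ is the $L^2$-projection onto holomorphic quadratic differentials. A weak solution exists until a closed geodesic shrinks to length zero [R]. Can this happen in finite time? The following was known.

* It cannot happen if $N$ contains no nonconstant harmonic sphere [RT2].
* Rupflin and Topping [RT3] analysed such a singularity and showed how to flow past it, should it occur.
* Robertson and Rupflin [RR] considered, on the collar $\mathcal C(\sigma)$ of a geodesic of length $\ell$, the image length
$$\mathscr L=\frac1{2\pi}\int_{\mathcal C(\sigma)}|u_s|\,ds\,d\theta .$$
They proved that persistent stretching $\mathscr L\ge c\,\ell^{-1/4-\delta}$ of a thin collar forces finite-time degeneration. They realised this for a *cylinder* mapping into a *noncompact* target. They obtained a compact target only for a different, rescaled flow, again on a cylinder.

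To my knowledge, no degenerating solution of (1.1) was known with either a closed domain or a closed target. For the rescaled flow, bounded $\mathscr L$ excludes degeneration [RR]. Robertson and Rupflin single out as the "much more important question" whether stretching is also necessary for (1.1). We settle both problems.

Define a smooth function on $\mathbb R^2$, vanishing to infinite order at $0$, by
$$F(v)=\exp\Big(-\frac{2+\cos(\arg v-|v|^{-5})}{3|v|^{1/3}}\Big),\qquad F(0)=0 .$$
Fix a smooth $\phi\ge0$ on the unit sphere $S^2$, supported in $\{|w_3|\le\frac12\}$, with integral $1$. A Riemannian 4-manifold *contains the model* if, for some $\epsilon\in(0,1)$, it has an open subset isometric to $\{|v|<\epsilon\}\times S^2$ with the metric
$$|dv|^2+\big(1+F(v)\phi(w)\big)g_{S^2}.$$

**Theorem.** *Let $N$ be a closed connected 4-manifold containing the model, and let $M$ and $\eta$ be as above. Let $\sigma\subset M$ be any homotopically nontrivial simple closed curve, and let $u_*:M\to N$ be any continuous map with $u_*|_\sigma$ null-homotopic. Then (1.1) has a smooth solution on an interval $[0,T)$, $T<\infty$, with $u(0)$ homotopic to $u_*$ and the following properties.*

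1. *(Degeneration.) The length $\ell(t)$ of the geodesic homotopic to $\sigma$ satisfies*
$$\frac{c}{T-t}\le\log\frac1{\ell(t)}\le\frac{C}{T-t}.$$
2. *(No stretching.) $\sup_{t<T}\int_{\mathcal C(\sigma)}(|u_s|+|u_\theta|)\,ds\,d\theta<\infty$. In particular $\mathscr L$ is bounded.*
3. *(No necks.) Write $g=\rho^2(ds^2+d\theta^2)$ on the collar. There is a function $s_0(t)$, the position of a single bubble, such that*
$$\lim_{R\to\infty}\ \sup_{t<T}\int_{\{|s-s_0(t)|\ge R,\ \rho\le1/R\}}(|u_s|+|u_\theta|)\,ds\,d\theta=0 .$$

*Moreover, there is a path of initial data such that every sufficiently $C^\infty$-close path contains a datum whose solution has these properties.*

The hypothesis on $u_*$ is necessary. If $u|_\sigma$ is not null-homotopic, every collar circle has an image of definite length, so $E\ge c/\ell$.

**Corollary.** *Every closed manifold of dimension at least four carries a smooth metric for which (1.1), on any $M$ and for any $\eta$, has a solution that degenerates in finite time with $\mathscr L$ bounded. On $T^2\times S^2$ this metric can be arbitrarily $C^\infty$-close to the standard product.*

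*Proof.* The manifold $D^2\times S^2$ embeds in $\mathbb R^4$, which settles dimension four. On $T^2\times S^2$, cut off $F$ at radius $2\epsilon$. The result tends to $0$ in $C^\infty$ as $\epsilon\to0$. In higher dimensions, embed this $T^2\times S^2$ in a ball with trivial normal bundle and use a product metric nearby, making it totally geodesic. ∎

**The mechanism.** The following picture is only motivation. Put $L\approx\log(1/\ell)$. A bubble $\{p(t)\}\times S^2$ sits at the centre of the collar, and $p$ spirals into $0$ along the valley of $F$, at radius $L^{-3}$ and angular speed $L^{16}$. The oscillation penetrates the collar only to hyperbolic depth $L^{-8}$. It creates almost no length, but enough energy to give $\dot L\sim L^{-6}L^{8}=L^2$.

Making a bubble wind by a non-analytic warping is an idea of Topping [T2], also used in [RR]. Weighted collar energies come from [RT2], and the use of antiholomorphic energy goes back to [T1]. The main new ingredients are the inequalities of Section 6 and the two Lyapunov functions of Section 7. I do not settle the cases of real-analytic targets or of targets of dimension two or three.

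## 2. The collar

We quote three facts. In (F2) and (F3), $C$ depends only on the genus.

**(F1)** [R] Smooth data have a unique maximal smooth solution on some $[0,T)$, and $\dot E=-\|u_t\|_{L^2}^2-\eta^{-2}\|g_t\|_{L^2}^2$. If $T<\infty$, then energy concentrates or the injectivity radius tends to zero. Also, $\Pi_g$ is locally Lipschitz in $g$. Hence, by uniqueness and parabolic estimates, smooth solutions depend continuously on their data on compact time intervals.

**(F2)** [RT2, Lemma 2.2 and §4] For any quadratic differential $\Psi$ we have $\|\Pi_g\Psi\|_{L^1}\le C\|\Psi\|_{L^1}$. Suppose $g_t=\operatorname{Re}\Pi_g\Psi$, $\ell<2\operatorname{arsinh}1$, and $\Psi=\psi\,dz^2$ on $\mathcal C(\sigma)$, where $z=s+i\theta$. Then
$$\Big|\dot\ell+\frac{\ell^2}{4\pi^3}\operatorname{Re}\int_{\mathcal C(\sigma)}\psi\rho^{-2}\,ds\,d\theta\Big|\le C\ell^2\|\Psi\|_{L^1}.$$

**(F3)** [RT4, Lemma 2.2] Along the flow, $|\partial_t\operatorname{inj}_g(x)^{1/2}|\le C\|g_t\|_{L^2}$.

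Let $r$ be the signed distance to the geodesic homotopic to $\sigma$. Put
$$\lambda=\frac{\ell}{2\pi},\quad L=\log\frac1\lambda,\quad \nu=\dot L,\quad a=\lambda\sinh r,\quad \omega=\frac{\lambda^2}{\rho^2}.$$
Then
$$a=\lambda\tan\lambda s,\quad \rho^2=a^2+\lambda^2,\quad da=\rho^2ds,\quad \partial_s\log\rho=a,\quad \omega=\cos^2\lambda s=\operatorname{sech}^2r .$$
The area form $dA=da\,d\theta$ is independent of time, because $g_t$ is trace-free.

For small $\lambda$, the collar contains $\{|a|\le\frac14\}$. We work on $\mathcal C=\{|a|\le a_0\}$, where $a_0\le e^{-5}$ is an absolute constant fixed in Lemma 3. We extend $\rho$ continuously from $\{|a|\le3a_0\}$ to $M$ by a constant.

Unless stated otherwise, $\int$ means $\int_{\mathcal C}ds\,d\theta$, and $\nabla$, $\Delta_0$ and $C^k(\mathcal C)$ refer to the flat metric $ds^2+d\theta^2$. Time derivatives of functions on $M$ are taken at fixed points of $M$. Write
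$$\psi_u=|u_s|^2-|u_\theta|^2-2i\langle u_s,u_\theta\rangle,\qquad \kappa=\eta^2/4\pi^2.$$

**Lemma 1.** *For a solution with bounded energy and small $\lambda$, there is $\mu(t)\in\mathbb C$ with $\operatorname{Re}\mu=\nu$ such that, on $\{|a|\le3a_0\}$,*
$$g_t=\operatorname{Re}(2\lambda^2\mu\,dz^2)+O(\rho^5),\qquad \mu=\frac{\kappa}{2\lambda}\int\omega\psi_u+O(\lambda),\tag{2.1}$$
$$|a_t|+|\partial_aa_t|\le C\rho^5,\qquad \partial_t\log\rho=-\nu\omega+O(\rho^4).\tag{2.2}$$
*The error in $g_t$ is measured with respect to $g$, and its covariant derivatives obey the same bound.*

*Proof.* Write $g_t=\operatorname{Re}\sum b_je^{jz}dz^2$. By (F2), this series is bounded on $\{|a|=\frac15\}$. A point with $|a|\le3a_0$ has flat distance at least $c/\rho$ from these circles. So the modes $j\ne0$ contribute $O(e^{-c/\rho})$.

Put $\mu=b_0/2\lambda^2$. The first variation of length gives $\nu=\operatorname{Re}\mu$. Applying this identity and (F2) to both $\Psi=\frac{\eta^2}4\Phi$ and $i\Psi$ gives (2.1).

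Let $e,\mathbf n$ be the unit tangent and normal of the geodesic. Its normal velocity $y$ satisfies the linearised geodesic equation
$$y''-y=\tfrac12(\nabla^g_{\mathbf n}g_t)(e,e)-(\nabla^g_eg_t)(e,\mathbf n).$$
The principal part of $g_t$ contributes nothing here, since its components in the frame $(\partial_s,\partial_\theta)/\rho$ are independent of $\theta$ and even in $r$. Thus $|y|\le C\lambda^5$ by the maximum principle. The first variation of distance gives
$$r_t=-y+\tfrac12\int_0^rg_t(\partial_r,\partial_r)\,dr=\nu\tanh r+O(\rho^5),$$
and the $r$-derivative of the error is also $O(\rho^5)$. Since $a_t=-\nu a+\rho r_t$ and $\rho\tanh r=a$, (2.2) follows. ∎

## 3. Initial data and the bootstrap

Let
$$Q(s,\theta)=(\operatorname{sech}s\cos\theta,\operatorname{sech}s\sin\theta,\tanh s),\qquad Q_{s_0,\theta_0}=Q(\cdot-s_0,\cdot-\theta_0).$$
Let $J$ be the complex structure on $S^2$ for which $Q$ is holomorphic, and let $\Omega(X,X')=JX\cdot X'$ be the area form. Embed $N$ isometrically in a Euclidean space.

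Fix $\Lambda\ge10$ and a small $\bar\lambda>0$. Let $\lambda_0,L_0$ be the initial values of $\lambda,L$. We call $(u_0,g_0)$ *admissible* if $\lambda_0<\bar\lambda$ and the following hold.

* **(A1)** $E(u_0,g_0)<\Lambda$ and $\rho^j|\nabla_{g_0}^ju_0|_{g_0}<\Lambda$ for $j=1,2,3$. Also $\operatorname{inj}>1/\Lambda$ outside $\{|a|<a_0/2\}$.
* **(A2)** On $\mathcal C$, the map $u_0=(v_0,w_0)$ takes values in the model, and
$$\|v_0-p_0\|_{C^1(\mathcal C)}+\|w_0-Q_{s_0,\theta_0}\|_{C^1(\mathcal C)}<\lambda_0^{10}$$
for some $\theta_0$ and some $|s_0|<\frac52\lambda_0^{-3/4}$. Here $p_0=n_0^{-3}e^{in_0^{15}}$ with $n_0=L_0-16\log L_0$.

These are open conditions.

**A path of admissible data.** Let $\lambda_0\to0$ with all other Fenchel–Nielsen coordinates fixed. The complements of $\{|a|<a_0/2\}$ converge smoothly.

Since $u_*|_\sigma$ is null-homotopic, we may deform $u_*$ to equal $(0,-e_3)$ on an annulus around $\sigma$. Within this annulus we insert the sphere $(0,Q)$ followed by its reverse, which does not change the homotopy class. Place the first sphere in $\{|a|<a_0/2\}$ and its reverse outside $\{|a|\le3a_0\}$. This gives a fixed smooth map on the complement of $\{|a|<a_0/2\}$, equal to $(0,\pm e_3)$ for $a_0/2\le\pm a\le3a_0$.

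Glue it to $(p_0,Q_{s_0,0})$ by a cutoff on $\{a_0\le|a|\le2a_0\}$. As $s_0$ ranges over $[-2\lambda_0^{-3/4},2\lambda_0^{-3/4}]$, we obtain a path of admissible data homotopic to $u_*$, with $\Lambda$ independent of $\lambda_0$.

From now on, $c,C>0$ depend only on $M,N,\eta,\Lambda$. The symbol $o(1)$ denotes a quantity tending to zero as $\bar\lambda\to0$, uniformly in time and in the admissible datum. We take $\bar\lambda$ sufficiently small.

**The main quantities.** While $u=(v,w)$ maps $\mathcal C$ into the model, put $m=\frac54$ and $b=w_s+Jw_\theta$, so that
$$\tfrac12|b|^2=\tfrac12|\nabla w|^2-\Omega(w_s,w_\theta).$$
Define
$$K=\frac1{2\lambda}\int\omega|\nabla v|^2,\qquad P=\frac1{2\lambda}\int\omega F(v)\phi(w)|\nabla w|^2,\qquad W=K+P+\frac1{2\lambda}\int\omega|b|^2,$$
$$D=\frac1\lambda\int_{\mathcal C}\omega|u_t|^2dA,\qquad H=\frac12\int\rho^{-m}|b|^2,\qquad \Xi=1+\|u_t\|_{L^2(M)}^2 .$$
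Let $p(t)$ be the average of $v$ over the central geodesic, and set
$$n=|p|^{-1/3},\quad \beta=\arg p-n^{15}\pmod{2\pi},\quad Y=L^{-16}e^{L-n},\quad Z=L^{-16}W,$$
with $\beta\in(-\pi,\pi]$.

The **bootstrap assumptions** are:

* **(B1)** $t\le L_0^{-1/2}$, $L\ge L_0/2$, and $\rho|du|_g\le2\Lambda$ on $M$.
* **(B2)** $u(\mathcal C)$ lies in the model, $|v|\le\epsilon/2$, and $\|w-Q_{s_0,\theta_0}\|_{C^1(\mathcal C)}\le\frac1{10}$ for some $\theta_0(t)$ and $|s_0(t)|\le4\lambda^{-3/4}$.
* **(B3)** $H\le L_0^{-1/4}$.
* **(B4)** $L^{-1}\le Y\le L$, $Z\le L$, and $|\beta|\le1$.

They hold strictly at $t=0$. Indeed, (A2) gives $H\le\lambda_0$, $Y=1+o(1)$, $Z=1+o(1)$ and $\beta=o(1)$ there.

**Proposition 2.** *Suppose a smooth solution with admissible data satisfies (B1)–(B4) on $[0,t_1]$. Then on this interval*
$$t\le C/L_0,\quad L\ge L_0-C,\quad \rho|du|_g\le\Lambda+o(1),\quad |v|+|\beta|=o(1),$$
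$$H\le CL_0^{-1/2},\qquad c\le Y\le C,\qquad c\le Z\le C.$$
*Also $\|w-Q_{s_0',\theta_0'}\|_{C^1(\mathcal C)}=o(1)$ for some $\theta_0'$ and some $s_0'$ with $|s_0'-s_0|\le C$. Finally, for $t\le t'\le t_1$,*
$$c\int_t^{t'}L^2\,dt-C\le L(t')-L(t)\le C\int_t^{t'}L^2\,dt+C.\tag{3.1}$$

This improves every assumption except the bound on $s_0$, which is handled in Section 8. Sections 4–7 prove the proposition, and (B1)–(B4) are assumed throughout them.

We record some immediate consequences. We have $\int\Xi\,dt\le C$, $\lambda^cL^C=o(1)$, $W\le L^{17}$ and $n=(1+o(1))L$. Since $\omega\le(\lambda/\rho)^m$,
$$\int\omega|b|^2\le\lambda^{5/4},\qquad W=K+P+o(1).\tag{3.2}$$
The *bubble region* $B=\{|s-s_0|\le1\}$ lies in $\{|a|\le5\lambda^{5/4}\}$. On $B$ we have $|\nabla w|\ge\frac12$, and on $\mathcal C\setminus B$ we have $|w_3|>\frac12$. Thus $\phi(w)$ is supported in $B$. By homotopy with $Q_{s_0,\theta_0}$,
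$$\int_{\mathcal C}w^*(\phi\Omega)=1,\qquad\text{and so}\qquad\tfrac12\int\phi(w)|\nabla w|^2=1+o(1).\tag{3.3}$$

## 4. Pointwise estimates

**Lemma 3.**

*(a) $\rho^2|\nabla_g^2u|_g+\rho^2|u_t|\le C$ on $M$. Outside $\{|a|<a_0\}$, the pair $(u,g)$ is $o(1)$-close to $(u_0,g_0)$ in $C^1$.*

*(b) There is an absolute $c_*>0$ such that, for $s_1\ge s_0+1$ and $\zeta=\min(\rho^{-m},e^{c_*(s-s_1)})$,*
$$\int_{\{s\ge s_1\}}\zeta|\nabla w|^2\le C\int_{\{s=s_1\}}|w_\theta|^2d\theta+o(1).\tag{4.1}$$
*The analogous estimate holds on the other side of $B$.*

*(c) $\|w-Q_{s_0',\theta_0'}\|_{C^1(\mathcal C)}=o(1)$ for some $\theta_0'$ and some $s_0'$ with $|s_0'-s_0|\le C$.*

*Proof.* (a) By (2.1), $|\mu|\le C/\lambda$. Hence $|\nabla_g^jg_t|_g\le C_j/\rho$ and $|\rho_t|\le C$ on $\{|a|\le3a_0\}$. Outside $\{|a|<\frac34a_0\}$, (F3), (2.2) and $t=o(1)$ keep the injectivity radius bounded below. The $L^1$ bound in (F2) then bounds all spatial derivatives of $g_t$ there.

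So on parabolic cylinders of radius $c\rho$, rescaled to unit size, the metrics are uniformly smooth in space and Lipschitz in time. By (B1), $u$ solves a heat equation with bounded right side on these cylinders. The $W^{2,p}$ and Schauder estimates, with (A1) near $t=0$, give the first claim.

The second claim follows by interpolation, since $\|u(t)-u_0\|_{L^2}\le(t\Lambda)^{1/2}=o(1)$. In particular, along $\partial\mathcal C$ the map $u$ is $o(1)$-close in $C^1$ to $(0,\pm e_3)$.

(b) Choose a compactly supported 1-form $\gamma$ on $\mathbb R^3$ with $d\gamma=\Omega$ on the upper hemisphere, and put $A(s)=\int_{\{s\}\times S^1}w^*\gamma$. For $s\ge s_1$ we have $A'=\int\Omega(w_s,w_\theta)\,d\theta$. Subtracting a constant form from $\gamma$ and using Poincaré's inequality gives $|A|\le C_*\int|w_\theta|^2d\theta$, with $C_*$ absolute.

Take $c_*=1/(4C_*)$, and fix $a_0$ so that $ma_0\le c_*$. Then $|\zeta'|\le c_*\zeta$. Integrating by parts on $\{s\ge s_1\}$,
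$$\tfrac12\int\zeta|\nabla w|^2\le H+\int\zeta A'\,ds\le H+[\zeta A]+\tfrac14\int\zeta|\nabla w|^2 .$$
The boundary term at $\partial\mathcal C$ is $o(1)$ by (a). This proves (4.1). Note also that $\zeta\ge1$ and $\int\zeta^{-1}\le C$, because
$$\rho^m\,ds\le|a|^{-3/4}da.\tag{4.2}$$

(c) Consider any sequence of solutions and times with $\lambda_0\to0$, and translate by $(s_0,\theta_0)$. By (a), a subsequence of the maps $w$ converges in $C^1_{\rm loc}$ to a finite-energy map $w_\infty$. By (B3) it is holomorphic. Since $|w_\infty-Q|\le\frac1{10}$, it has degree one, so it is a Möbius map.

Apply (4.1) with $s_1=s_0+R$, and then Cauchy–Schwarz. We find that $\int_{\{s\ge s_0+R\}}(|\nabla w|+|\nabla w|^2)$ tends to zero if we first pass to the limit in the sequence and then let $R\to\infty$. By the $C^2$ bound and the boundary values, $w$ is $C^1$-close to $e_3$ on this region in the same sense. The same holds with $-e_3$ on the other side.

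Hence $w_\infty$ maps the two ends to the two poles, so it is a translate of $Q$. The convergence holds in $C^1$ on all of $\mathcal C$. ∎

Write $F'$ for the gradient of $F$, and put $q=|F'(p)|/\lambda$. The $v$-component of the flow is
$$v_t=\Delta_gv-\tfrac12F'(v)\phi(w)|dw|_g^2.\tag{4.3}$$
Outside $B$ this is the linear heat equation.

**Lemma 4.** *On $\mathcal C$ we have $|v|=o(1)$ and $|v|\le C\log^{-3}(1/\rho)$. On $B$ we have $F(v)+|F'(v)|\le\lambda L^C$. Moreover*
$$P=(1+o(1))L^{16}Ye^{n(1-\cos\beta)/3},\qquad\Big|\tfrac12\int F'(v)\phi(w)|\nabla w|^2\Big|=(1+o(1))\lambda q,\tag{4.4}$$
$$cL^{-11}P\le q\le L^C,\qquad\text{and}\qquad q\ge P\ \text{ if }P>2L^{16}Y.\tag{4.5}$$
*In particular $W\ge P\ge\frac12L^{15}$ and $q\ge cL^4$.*

*Proof.* On $\{|a|\le\lambda^{6/5}\}\supset B$, the circle averages of $v$ differ from $p$ by at most $C(\lambda^{-4/5}\lambda K)^{1/2}$. Interpolation with the $C^2$ bound gives $|\nabla v|\le C(\lambda K)^{1/4}$ there. Hence $|v-p|\le\lambda^{1/11}$, and so $|v|\le CL^{-3}$, on this region.

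On the rest of $\mathcal C$ put $\Theta=\log^{-3}(1/|a|)$. Since $\Theta''\le0$,
$$\Delta_g\Theta=\rho^2\Theta''+2a\Theta'\le2\Theta.$$
By (2.2), $|\Theta_t|\le C\Theta$. Thus $e^{Ct}\Theta$ is a supersolution of the heat equation. A fixed multiple of it dominates $|v|$ on the parabolic boundary, where also $|v|=o(1)$. The maximum principle gives both bounds on $|v|$.

We have $F(p)=e^{-n}e^{n(1-\cos\beta)/3}$. Along a curve on which $\beta$ is constant, $|dp/dn|\le Cn^{11}$ and $|d\log F/dn|\ge\frac13$. Hence $|F'(p)|\ge cL^{-11}F(p)$.

Within distance $\lambda^{1/11}$ of $p$ we have $|F'|+|F''|\le L^CF$. Therefore, on $B$,
$$F(v)=(1+o(1))F(p),\qquad F'(v)=F'(p)+o(1)|F'(p)|.$$
With (3.3), this gives $\lambda P=(1+o(1))F(p)$, then (4.4), the first part of (4.5), and the bound on $B$.

If $P>2L^{16}Y$, then $n(1-\cos\beta)\ge1$, so $|\sin\beta|\ge cn^{-1/2}$. The angular derivative of $F$ then gives $|F'(p)|\ge\frac13n^4|\sin\beta|F(p)\ge2F(p)$, whence $q\ge P$. ∎

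Interpolation now gives $|\nabla v|=o(1)$. Together with Lemma 3, this proves $\rho|du|_g\le\Lambda+o(1)$ on $M$.

## 5. Weighted energy estimates

By Lemma 3(a), the boundary terms on $\partial\mathcal C$ below are bounded by $C$ times the value of the weight there. This includes the terms caused by the motion of $\partial\mathcal C$.

Let $\tau_g(w)$ be the tension field of $w$ as a map into the round sphere. The second component of the flow is $w_t=\tau_g(w)+G$, where
$$(1+F\phi)\rho^2G=\phi\sum_i(F'\cdot v_i)w_i+F\Big(\sum_i(\operatorname{grad}\phi\cdot w_i)w_i-\tfrac12|\nabla w|^2\operatorname{grad}\phi\Big)$$
and $i$ ranges over $s,\theta$. The last bracket vanishes when $b=0$, so it is $O(|b||\nabla w|)$. Thus $G$ is supported in $B$, and
$$\int_{\mathcal C}|G|^2dA\le L^C\int_B(|\nabla v|^2+|b|^2)=o(1).\tag{5.1}$$

With $\nabla b$ denoting the covariant derivative, put
$$D_w=\int_{\mathcal C}\rho^{-m}|\tau_g(w)|^2dA,\qquad I=\int\rho^{-2-m}\big(|\nabla b|^2+|b|^2|\nabla w|^2\big).$$
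By (5.1), $\lambda^mD_w\le C\Xi$.

**Lemma 5.** *We have*
$$\int\omega|v_\theta|^2\le\lambda^2L^C\Xi,\qquad\int_B|\nabla v|^2\le\lambda^{3/2}L^C\Xi,\qquad I\le C(D_w+1).\tag{5.2}$$
*For every positive weight $\zeta(s)$,*
$$\Big|\int\zeta(\psi_w-|b|^2)\Big|\le CI^{1/2}\sup\zeta\rho^{1+m/2}.\tag{5.3}$$
*Consequently, for $j=1,2$,*
$$\int\omega^j\psi_u=\int\omega^j|\nabla v|^2+O(\lambda\Xi^{1/2}),\qquad \mu=\kappa K+O(\Xi^{1/2}).\tag{5.4}$$

*Proof.* Since $|\omega_s|\le2\lambda\omega^{1/2}$, integration by parts and (4.3) give
$$\int\omega|\nabla^2v|^2\le C\int\omega|\Delta_0v|^2+C\lambda^2\le\lambda^2L^C\Xi .$$
Poincaré's inequality on circles gives the first bound in (5.2). The second follows from
$$\sup_s\ \omega\int_{S^1}|\nabla v|^2d\theta\le C\lambda^2+C(\lambda K)^{1/2}\Big(\lambda^2+\int\omega|\nabla^2v|^2\Big)^{1/2}.$$

Next, $(\nabla_s-J\nabla_\theta)b=\rho^2\tau_g(w)$. For a section $X$ of $w^*TS^2$, commuting derivatives gives, up to boundary terms,
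$$\int|(\nabla_s-J\nabla_\theta)X|^2=\int\big(|\nabla X|^2+\Omega(w_s,w_\theta)|X|^2\big).$$
Take $X=\rho^{-1-m/2}b$ and use $|\partial_s\log\rho|\le\rho$. This yields
$$I\le C(D_w+1)+C\int\rho^{-2-m}|b|^4 .$$

Divide $\mathcal C$ into cylinders of $r$-width between $1$ and $2$. On each, $\rho$ is comparable to a constant $\rho_j$, and the flat length is comparable to $1/\rho_j$. On such a cylinder,
$$\|f\|_4^4\le C\big(\|f\|_2^2\|\nabla f\|_2^2+\|f\|_2^3\|\nabla f\|_2+\rho_j\|f\|_2^4\big).$$
To see this, apply the one-dimensional Gagliardo–Nirenberg inequality to the circle average of $f$, and the Ladyzhenskaya and Poincaré inequalities to the remainder.

For $f=|b|$, (B3) gives $\|f\|_2^2=o(1)\rho_j$. Hence $\|f\|_4^4\le o(1)(\|\nabla f\|_2^2+\rho_j^2\|f\|_2^2)$. Summing, $\int\rho^{-2-m}|b|^4\le o(1)(I+H)$. This proves (5.2).

For (5.3), note that $\psi_w-|b|^2=2(Jb)\cdot w_\theta-2i\,b\cdot w_\theta$. Regard $X=b$ or $Jb$ as $\mathbb R^3$-valued. On each circle,
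$$\Big|\int X\cdot w_\theta\,d\theta\Big|\le\|\partial_\theta X\|_2\|w_\theta\|_2,\qquad|\partial_\theta X|\le|\nabla b|+|b||\nabla w|.$$
Cauchy–Schwarz and the energy bound give (5.3).

Finally, $\psi_u=\psi_v+\psi_w+F\phi\,\psi_w$. We treat the three terms in turn.

* Since $|\psi_v-|\nabla v|^2|\le C|v_\theta||\nabla v|$, replacing $\psi_v$ by $|\nabla v|^2$ costs at most $\lambda^{3/2}L^C\Xi^{1/2}$.
* By (3.2) and (5.3), $\psi_w$ contributes at most $\lambda^{5/4}+C\lambda(\lambda^mI)^{1/2}\le C\lambda\Xi^{1/2}$.
* The last term contributes at most $\lambda L^C\int_B|b|\le\lambda$.

Together with (2.1), this proves (5.4). ∎

In particular, $\nu\ge-C\Xi$ and $|\mu|\le\nu+C\Xi$.

**Lemma 6.** *We have $H\le CL_0^{-1/2}$, and*
$$\dot W\le-\tfrac12D+\kappa K(P-K)+C\Xi W,\qquad\int_t^{t'}\lambda D\,dt\le C\lambda(t)W(t).\tag{5.5}$$

*Proof.* Let $\mathfrak e=\frac12|\nabla u|^2-\Omega(w_s,w_\theta)$, and let $\zeta$ be $\omega$ or $\rho^{-m}$. The first variation of the energy, the closedness of $\Omega$, and (2.1) give
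$$\begin{aligned}\frac d{dt}\int\zeta\mathfrak e={}&-\int_{\mathcal C}\zeta\langle\tau_g(u),u_t\rangle dA-\int\zeta_s\big(\langle u_t,u_s\rangle+w_t\cdot Jw_\theta\big)\\&+\int\zeta_t\mathfrak e-\operatorname{Re}\Big(\bar\mu\int\zeta\omega\psi_u\Big)+O(\zeta|_{\partial\mathcal C}).\end{aligned}\tag{5.6}$$
The same identity holds with $u$ replaced by the round-sphere-valued map $w$, and $\mathfrak e$ by $\frac12|b|^2$. Both weights satisfy $|\zeta_s|\le2\rho\zeta$.

*The estimate for $H$.* Use the version for $w$ with $\zeta=\rho^{-m}$. The bracket in (5.6) is then $w_t\cdot b$. By Young's inequality, (2.2) and (5.3),
$$\dot H\le-\tfrac12D_w+C\int_{\mathcal C}\rho^{-m}|G|^2dA+\big(\tfrac m2-1\big)\nu\int\omega\rho^{-m}|b|^2+C|\mu|\lambda^{3/8}I^{1/2}+C.$$
Since $|\nabla w|\ge\frac12$ on $B$, (5.1) and (5.2) bound the second term by $L^C(\lambda^{1/4}\Xi+\lambda^2I)$. The third is at most $C\Xi H$, because $m<2$. The fourth is at most $\lambda^{3/8}L^C(\Xi+I)$. Absorbing $I$ by (5.2), we obtain
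$$\dot H\le C\Xi H+C+\lambda^{1/5}\Xi .$$
Gronwall's inequality and (B1) give $H\le CL_0^{-1/2}$.

*The estimate for $W$.* Use (5.6) with $\zeta=\omega$, so that $\int\zeta\mathfrak e=\lambda W$. The bracket is
$$v_t\cdot v_s+F\phi\,w_t\cdot w_s+w_t\cdot b=O(|u_t|\mathfrak e^{1/2}).$$
So the first line of (5.6) is at most $-\frac12\lambda D+C\lambda W$.

By (2.2), $\omega_t=-2\nu\omega(1-\omega)+O(\lambda^2)$. By (5.4), $\nu\ge-C\Xi$ and $W\ge1$, the second line is at most
$$-\nu\int\omega(1-\omega)|\nabla v|^2-\nu\int\omega^2|\nabla v|^2+C\lambda\Xi W=-2\lambda\nu K+C\lambda\Xi W.$$
Therefore
$$\frac d{dt}(\lambda W)\le\lambda\big(-\tfrac12D-2\nu K+C\Xi W\big).$$
Gronwall's inequality gives the integral bound in (5.5). Also $\dot W\le-\frac12D+\nu(W-2K)+C\Xi W$. Now (3.2) and (5.4) give the differential inequality. ∎

## 6. The motion of the bubble

The first inequality says that a force on the bubble causes dissipation that is *cubic* in the force. The second bounds $K$, on average, by the force.

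**Lemma 7.** *Let $\mathcal M=\frac1{2\lambda}\int_{\mathcal C}\omega|v|^2dA$. Then $\mathcal M=o(1)$, and*
$$D\ge cL^3q^3,\qquad\dot{\mathcal M}\le-K+CL^{-3}q+C\Xi.\tag{6.1}$$
*In particular $D\ge1$.*

*Proof.* For $\lambda^{1/5}\le h\le1$, take a standard cutoff $\chi(a)$ equal to $1$ on $\{|a|\le h\lambda\}\supset B$ and supported in $\{|a|\le2h\lambda\}$. Its support has area at most $Ch\lambda$. On the support, $|\Delta_g\chi|\le Ch^{-2}$, $|v|\le CL^{-3}$ and $\omega\ge\frac15$.

Test (4.3) with $\chi$, move $\Delta_g$ onto $\chi$, and use (4.4). This gives
$$q\le C_1(hD)^{1/2}+C_1L^{-3}/h .$$
Choose $h=2C_1L^{-3}/q$, which is allowed since $cL^4\le q\le L^C$. The first inequality follows.

Substituting $a=\lambda x$ and splitting at $|x|=\lambda^{-1/2}$, Lemma 4 gives $\mathcal M\le C(L^{-6}+\lambda^{1/2})$. Test (4.3) with $\omega v/\lambda$. Since $|\Delta_g\omega|\le C\omega$ and $|\partial_t(\omega/\lambda)|\le C(1+|\nu|)\omega/\lambda$, we get
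$$\dot{\mathcal M}\le-2K+CL^{-3}q+C(1+|\nu|)\mathcal M+C\lambda .$$
The second inequality follows from $|\nu|\le C(K+\Xi)$. ∎

The next inequality says that the bubble cannot wind without pinching the collar or dissipating energy.

**Lemma 8.** *There is a function $\tilde n(t)=n(t)+o(1)$ such that*
$$\dot{\tilde n}\le\tfrac\kappa4K+C_2L^{-16}D+C\Xi.\tag{6.2}$$

*Proof.* Let a bar denote the circle average, viewed as a function of $(a,t)$. Since $dA$ is independent of time, differentiating $\int\chi(a)v\,dA$ for test functions $\chi$ gives
$$\partial_t\bar v=\overline{v_t}-\partial_a\overline{a_tv}.$$
For $|a|\le\lambda$, the last term is $O(\lambda^3)$ by (2.2) and (B1).

Put $U(x,t)=L^3\bar v(\lambda x,t)$ for $x\in[0,1]$. Then $|U|\le C$, and $U(0,t)=L^3p$ has norm $1+o(1)$. With norms in $L^2(0,1)$,
$$\|U_x\|\le CL^3K^{1/2},\qquad U_t=-\nu xU_x+V,\qquad\|V\|\le C(L^3D^{1/2}+|\nu|).$$

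Fix a smooth compactly supported 1-form $\vartheta$ on $\mathbb R^2$ that equals $d\arg$ near the unit circle. Then
$$\partial_x\big(\vartheta(U_t)\big)-\partial_t\big(\vartheta(U_x)\big)=d\vartheta(U_x,U_t)=d\vartheta(U_x,V).$$
Multiply by $1-x$ and integrate. With $\mathcal N=\int_0^1(1-x)\vartheta(U_x)\,dx$, we obtain
$$\begin{aligned}\frac d{dt}(n^{15}+\beta+\mathcal N)&=\int_0^1\big(\vartheta(U_t)-(1-x)\,d\vartheta(U_x,V)\big)dx\\&\le CL^3(1+K)^{1/2}\big(L^3D^{1/2}+|\nu|\big).\end{aligned}$$

Since $K\le L^{17}$, we have $|\mathcal N|\le CL^{12}$. So $\tilde n=(n^{15}+\beta+\mathcal N)^{1/15}$ equals $n+o(1)$, and
$$\dot{\tilde n}\le CL^{-8}(1+K)^{1/2}D^{1/2}+CL^{-2}|\nu|.$$
Young's inequality and (5.4) give (6.2). ∎

## 7. Closing the bootstrap

We use the following observation twice. If $f(0)\le C$, and $\dot f\le C\Xi$ whenever $f$ exceeds a fixed constant, then $f$ is bounded above by a fixed constant. This holds because $\int\Xi\,dt\le C$.

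**Step 1: $Z\le C$.** By (5.5) and $\nu\ge-C\Xi$,
$$\frac d{dt}\log Z\le-\frac D{2W}+\kappa K+C\Xi.\tag{7.1}$$
By (6.1) and Young's inequality,
$$CL^{-3}q\le CL^{-4}D^{1/3}\le\frac D{4W}+CL^2Z^{1/2}.$$
Hence $f_1=\log Z+2\kappa\mathcal M$ satisfies
$$\dot f_1\le-\frac D{4W}-\kappa K+CL^2Z^{1/2}+C\Xi.\tag{7.2}$$

By (4.5) and (6.1), $D\ge cL^{-30}P^3$. So if $P\ge W/3$, then $D/W\ge cL^2Z^2$. Otherwise $K\ge W/3=L^{16}Z/3$. In both cases $\dot f_1\le C\Xi$ once $Z$ exceeds a fixed constant. Thus $Z\le C$.

**Step 2: $Y\ge c$.** If $P\le2L^{16}Y$, then $\kappa K(P-K)\le2\kappa L^{16}KY$. Otherwise (4.5) and (6.1) give $D\ge cL^3P^3$, so $\kappa K(P-K)\le\kappa P^2\le D/4$. In either case, (5.5) and Step 1 yield
$$\dot Z\le-\tfrac14L^{-16}D+2\kappa KY+C\Xi .$$
Put
$$f_2=\tilde n-L+16\log L+4C_2Z=-\log Y+O(1).$$
When we add (6.2), the terms in $D$ cancel. By (5.4),
$$\dot f_2\le-\kappa K\big(\tfrac12-8C_2Y\big)+C\Xi .$$
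So $\dot f_2\le C\Xi$ whenever $f_2$ is large. Thus $Y\ge c$.

**Step 3: the rate.** By (4.4), $Ye^{n(1-\cos\beta)/3}\le2Z\le C$. Hence $Y$, $Z$ and $L^{-16}P$ are all comparable to $1$, and $|\beta|\le CL^{-1/2}$. It follows that $D/W\ge cL^2$. Now (7.1), (7.2) and (5.4) give
$$\frac d{dt}\log Z\le-cL^2+\dot L+C\Xi,\qquad\dot f_1\le-\dot L+CL^2+C\Xi .$$
Since $\log Z$ and $f_1$ are bounded, integration gives (3.1). In particular $L(t')\ge L(t)-C$ for $t'\ge t$.

By (3.1), the function $f(t')=\frac12L(t)+c\int_t^{t'}L^2\,dt$ satisfies $f\le L$, and hence $\dot f\ge cf^2$. Therefore
$$t'-t\le C/L(t).\tag{7.3}$$
Taking $t=0$ completes the proof of Proposition 2. ∎

## 8. Keeping the bubble at the centre

We now select the initial position of the bubble by a shooting argument. Define
$$\alpha(t)=\int_{\mathcal C}a\;w^*(\phi\Omega),\qquad\xi=\lambda^{-5/4}\alpha .$$
Under (B1)–(B4), (3.3) gives $\alpha=\lambda\tan(\lambda s_0)+O(\lambda^2)$. Thus
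$$\xi=\lambda^{3/4}s_0+o(1).\tag{8.1}$$
The form $\phi\Omega$ is closed, so
$$\dot\alpha=\int_{\mathcal C}a_t\,w^*(\phi\Omega)-\int\rho^2\phi(w)\Omega(w_t,w_\theta)=O(\lambda^{3/2}D^{1/2}).$$
For $t'\ge t$ we have $\lambda(t')\le C\lambda(t)$. Cauchy–Schwarz and (5.5) then give
$$|\alpha(t')-\alpha(t)|\le C\lambda(t)^{3/2}L(t)^8\le\tfrac12\lambda(t)^{5/4}.\tag{8.2}$$

For an admissible datum, let $T$ be the maximal smooth existence time. Let $T^*$ be the supremum of those $t_1<T$ such that, on $[0,t_1]$, (B1)–(B4) hold strictly and $|\xi|<3$. Then $T^*>0$.

If $T^*<T$, then (B1)–(B4) hold on $[0,T^*]$. By Proposition 2 and (8.1), they still hold strictly at $T^*$. Hence
$$T^*<T\quad\Longrightarrow\quad|\xi(T^*)|=3.\tag{8.3}$$

Let $\mathcal U_\pm$ be the set of admissible data for which $\pm\xi(t)>1$ at some $t<T^*$. These sets are open by continuous dependence. They are disjoint, because by (8.2) $\alpha$ cannot change sign after a time at which $|\xi|>1$.

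The path of Section 3 has $\xi(0)=\pm2+o(1)$ at its ends. So it joins $\mathcal U_-$ to $\mathcal U_+$ through admissible data, and so does every sufficiently close path. By connectedness, each such path contains a datum in neither set.

For this datum, (8.3) gives $T^*=T$. Thus Proposition 2 applies on all of $[0,T)$, and $T\le C/L_0<\infty$.

If $L$ stayed bounded, then $|du|_g$ would be bounded and the injectivity radius bounded below, contradicting (F1). Since $L(t')\ge L(t)-C$, we get $L\to\infty$ as $t\uparrow T$. By (7.3), $L(t)\le C/(T-t)$.

Conversely, by (3.1), $f(t')=2L(t)+C\int_t^{t'}L^2\,dt$ satisfies $f\ge L$ and $\dot f\le Cf^2$. It blows up at $T$, so $L(t)\ge c/(T-t)$. This proves part 1 of the Theorem.

## 9. No stretching and no necks

It remains to prove parts 2 and 3 for the solutions just found. The part of $\mathcal C(\sigma)$ where $|a|\ge a_0/2$ has bounded flat length, and $|\nabla u|$ is bounded there. We may therefore ignore it.

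**The component $w$.** Apply (4.1) with $s_1=s_0+1$, and its analogue on the other side. Cauchy–Schwarz and (4.2) give $\int|\nabla w|\le C$, and
$$\int_{\{|s-s_0|\ge R,\ \rho\le1/R\}}|\nabla w|\le C\big(R^{-1/4}+e^{-c_*R}\big)^{1/2}.$$

**The component $v$.** It suffices to prove
$$\int_{\{|a|\le\lambda^{6/5}\}}|\nabla v|\le\lambda^{1/11},\qquad\frac{|\nabla v|}{\rho^2}\le\frac C{|a|\log^2(1/|a|)}\quad\text{for }\lambda^{6/5}\le|a|\le\frac{a_0}2.\tag{9.1}$$
Indeed, $ds=\rho^{-2}da$, and $\{\rho\le1/R\}$ is empty unless $\lambda\le1/R$. So (9.1) gives $\int|\nabla v|\le C$ and $\int_{\{\rho\le1/R\}}|\nabla v|\le C/\log R$.

The first bound in (9.1) follows from Cauchy–Schwarz and $K\le L^{17}$.

For the second, fix a point in the stated range at a time $t_1$, and let $a_1,\rho_1$ be the values of $a,\rho$ there. Note that $|a_1|\ge c\rho_1^{6/5}$. Put
$$L_1=\log(1/\rho_1),\qquad h=|a_1|/L_1,\qquad\delta=h/\rho_1\le1/L_1,$$
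and consider the space-time region
$$\mathcal R=\{|a-a_1|\le h,\ \max(0,t_1-\delta^2)\le t\le t_1\}.$$

We claim that $\lambda(t)\le C\rho_1$ at these times. Suppose $L(t)<L_1$. Since $L(t_1)\ge L_1$, there is a first $t'\in(t,t_1]$ with $L(t')=L_1$. Then (3.1) gives $L_1-L(t)\le C+CL_1^2\delta^2\le C$, proving the claim.

We also have $\lambda(t)\ge c\lambda(t_1)$. Hence $\rho$ is comparable to $\rho_1$ on $\mathcal R$, and $|v|\le CL_1^{-3}$ there. Moreover $5\lambda(t)^{5/4}=o(1)\rho_1^{6/5}$. So $\mathcal R$ avoids the bubble region, and $v$ solves the heat equation on $\mathcal R$.

By (2.1) and Bochner's formula, on $\mathcal R$ we have
$$(\partial_t-\Delta_g)|dv|_g^2\le-2|\nabla_g^2v|_g^2+k(t)|dv|_g^2,\qquad k=C\Big(1+\frac{|\mu|\lambda^2}{a_1^2+\lambda^2}\Big).$$
The time integral of $k$ over $\mathcal R$ is bounded, because $|\mu|\le\nu+C\Xi$ and
$$\frac{\nu\lambda^2}{a_1^2+\lambda^2}=-\frac12\frac d{dt}\log(a_1^2+\lambda^2).$$

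Choose a cutoff $\chi(a,t)$ equal to $1$ at $(a_1,t_1)$ and vanishing where $|a-a_1|=h$ or $t=t_1-\delta^2$. By (2.2) we can arrange $|d\chi|_g^2+|\Delta_g\chi|+|\chi_t|\le C\delta^{-2}$. Since $(\partial_t-\Delta_g)|v|^2=-2|dv|_g^2$, the function
$$e^{-\int k\,dt}\chi^2|dv|_g^2+C\delta^{-2}|v|^2$$
is a subsolution of the heat equation on $\mathcal R$ for large $C$. Here the integral of $k$ starts at the initial time of $\mathcal R$.

On the parabolic boundary this function is at most $C\delta^{-2}L_1^{-6}$. If $\mathcal R$ reaches $t=0$, we use here that $|dv_0|_g\le\lambda_0^9\le C\rho_1^9$. By the maximum principle, $|dv|_g\le C\delta^{-1}L_1^{-3}$ at the chosen point. Thus
$$\frac{|\nabla v|}{\rho_1^2}\le\frac C{hL_1^3}=\frac C{|a_1|L_1^2}.$$
Since $L_1\ge c\log(1/|a_1|)$, this proves (9.1) and completes the proof of the Theorem. ∎
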